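\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ratmap}{\dashrightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{note}[thm]{Note}

\begin{document}
\title{Sharp Volume Criteria for Extending Meromorphic Maps Across a Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
This paper concerns isolated singularities of meromorphic maps into compact complex spaces which need not be K\"ahler. We will ask how far the volume of the image decides whether such a singularity is removable.

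Let $B\subset\C^k$ be the unit ball, $B^*=B\setminus\{0\}$, and $\beta=i\del\dbar|z|^2$. Let $X$ be a reduced compact complex space with a Hermitian form $\omega$. For a meromorphic map $f:B^*\ratmap X$ put
\[
V_f(r)=\int_{r<|z|<1/2}(f^*\omega)^k,\qquad W_f(r)=\int_{r<|z|<1/2}(f^*\omega+\beta)^k .
\]
These measure the volume of the image, counted with multiplicity, and the volume of the graph.

Section \ref{Prelim} fixes notation and records a pointwise inequality. In section \ref{Finite} we will use that inequality to bound the volume of the graph by the volume of the image, with no assumption on the target.

\begin{thm}\label{intro finite}
Let $X$ be a reduced compact complex space and $f:B^*\ratmap X$ a meromorphic map or correspondence. Then there is a constant $C$ such that
\[
W_f(r)\leq C\,(V_f(r)+1)\quad\text{for all}\ 0<r<1/2 .
\]
In particular, $f$ extends meromorphically to $B$ if and only if $V_f$ is bounded.
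\end{thm}

In section \ref{Slow} we will allow the volume to be infinite and ask how slowly it can grow. For a class of targets which includes every compact manifold of dimension $k$, the threshold is a double logarithm.

\begin{thm}\label{intro loglog}
Let $k\geq2$ and let $X$ be a compact complex manifold carrying a $\del\dbar$-closed $(k-1,k-1)$-form which is positive on every complex $(k-1)$-plane. Let $f:B^*\ratmap X$ be a meromorphic map whose indeterminacy locus has dimension at most $1$, as is automatic if $k\leq3$ or $f$ is holomorphic. If
\[
\liminf_{r\to0}\frac{V_f(r)}{\log\log(1/r)}=0,
\]
then $f$ extends meromorphically to $B$.

For every $k\geq2$ there is a holomorphic map from $B^*$ to a compact manifold of dimension $k$ which has no meromorphic extension and satisfies $W_f(r)=O(\log\log(1/r))$.
\end{thm}

For general targets there is no threshold at all. Thus the boundedness in theorem \ref{intro finite} cannot be replaced by any unbounded rate of growth.

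\begin{thm}\label{intro slow}
For every $k\geq2$ there is a compact complex manifold $X$ of dimension $k+2$ with the following property. Given any function $\phi$ with $\phi(r)\to\infty$ as $r\to0$, there is a holomorphic immersion $f:B^*\to X$ which has no meromorphic extension to $B$ and satisfies
\[
W_f(r)\leq\phi(r)\quad\text{for all sufficiently small}\ r .
\]
\end{thm}

The starting point for these questions is the K\"ahler case, where no volume hypothesis is needed.

\begin{thm}[Griffiths \cite{Gr}, Siu \cite{Si}]
If $k\geq2$ and $X$ is a compact K\"ahler manifold, then every meromorphic map $B^*\ratmap X$ extends meromorphically to $B$.
\end{thm}

This fails for the projection of $B^*$ to a Hopf manifold, whose volume grows like $\log(1/r)$. S. Ivashkovich \cite{Iv1} developed the extension theory for non-K\"ahler targets, and showed that for a pluriclosed metric the obstruction is a period over a sphere. The problem of whether a finite volume image suffices for an arbitrary compact target goes back to his lists of open questions \cite{Iv1,Iv2}. The recent paper \cite{Ext} gives a positive answer under auxiliary hypotheses on $X$ \cite[Theorem 4.6]{Ext}, and leaves open the following two questions.

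\begin{que}[\protect{\cite[Question 8.2]{Ext}}]\label{Q1}
Let $X$ be a compact manifold with no pluriclosed metric and $\dim X\geq k\geq3$. Does $\int(f^*\omega)^k<\infty$ imply that $f$ extends meromorphically?
\end{que}

\begin{que}[\protect{\cite[Question 8.4]{Ext}}]\label{Q2}
Does $W_f(r)=o(\log(1/r))$ imply that $f$ extends meromorphically?
\end{que}

Theorem \ref{intro finite} answers question \ref{Q1} affirmatively. Theorems \ref{intro loglog} and \ref{intro slow} answer question \ref{Q2} negatively and show what takes its place. The examples are built with the gluing construction of Kato \cite{Ka}. For theorem \ref{intro slow} we combine it with the method by which Khintchine \cite{Kh} constructed singular vectors in Diophantine approximation.

\section{Preliminary Discussion of Graphs and Volumes}\label{Prelim}
\subsection{Analytic Sets and Known Extension Theorems}\ \\
\indent
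The letter $X$ will always denote a reduced compact complex space, and in section \ref{Slow} a manifold. Smooth forms on $X$ are locally restrictions of smooth forms under an embedding in an open subset of some $\C^n$. The form $\omega$ is locally the restriction of a positive definite $(1,1)$-form. Any two choices of $\omega$ are comparable, so the choice plays no role in our statements. The constant $C$ may change from line to line.

It will be convenient to let the dimension of the ball vary independently. Until the end of section \ref{Finite}, $B$ is the unit ball of $\C^N$.

\begin{defn}
For a closed analytic subset $\Gamma\subset B^*\times X$ of pure dimension $k\geq1$, let
\begin{align*}
V_\Gamma(r)&=\int_{\Gamma\cap\{r<|z|<1/2\}}\omega^k,\\
W_\Gamma(r)&=\int_{\Gamma\cap\{r<|z|<1/2\}}(\omega+\beta)^k,\\
b_\Gamma&=\int_{\Gamma\cap\{1/2\leq|z|\leq3/4\}}(\omega+\beta)^k .
\end{align*}
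\end{defn}

Here forms are pulled back from the two factors and integrated over the regular locus. By Lelong's theorem \cite{Le}, analytic sets have locally finite volume, and Stokes' formula holds on them for compactly supported smooth forms. In particular the three integrals are finite for $r>0$.

When $N=k$, a \textit{meromorphic correspondence} $f:B^*\ratmap X$ is given by its graph, an irreducible $\Gamma$ as above which projects onto $B^*$. It is a \textit{meromorphic map} if the projection has degree one. We write $V_f$ and $W_f$ for $V_\Gamma$ and $W_\Gamma$. Since $X$ is compact, $f$ extends meromorphically to $B$ exactly when the closure of $\Gamma$ in $B\times X$ is analytic.

We will use two extension theorems from the literature.

\begin{thm}[Bishop \cite{Bi}]\label{Bishop}
Let $A$ be an analytic subset of an open set $U\subset\C^n$, and let $\Gamma$ be a closed analytic subset of $U\setminus A$ of pure dimension and finite volume. Then the closure of $\Gamma$ in $U$ is analytic.
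\end{thm}

The second is the one-parameter case of Ivashkovich's continuity principle. It is needed only for theorem \ref{intro loglog}. Let $\Delta^l(a)$ be the polydisc of radius $a$ in $\C^l$.

\begin{thm}[Ivashkovich \protect{\cite[\S1]{Iv1}}]\label{CP}
Let $X$ be a compact complex manifold, $0<a'<a$, and let
\[
f:\Delta^1(\delta)\times\big(\Delta^l(a)\setminus\overline{\Delta^l(a')}\big)\to X
\]
be holomorphic. Suppose that for a sequence of nonzero points $w_j\to0$ the maps $f(w_j,\cdot)$ extend meromorphically to $\Delta^l(a)$, and that the graphs of these extensions have uniformly bounded volume. Then $f$ extends meromorphically to $\Delta^1(\delta')\times\Delta^l(a)$ for some $\delta'>0$.
\end{thm}

\subsection{A Pointwise Inequality}\ \\
\indent
Integration by parts on $\Gamma$ produces terms involving $\del\omega$. The next lemma bounds them by two neighboring mixed volumes. In its statement, forms of top degree on the tangent space of $\Gamma$ are regarded as numbers by dividing by any positive volume form.

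\begin{lem}\label{CS}
Let $0\leq m\leq k-1$, put $l=k-m-1$, and let $\eta$ be a smooth $(m+1,m)$-form on $X$. There is a constant $C$, independent of $\Gamma$, such that for every $(1,0)$-covector $\xi$ at a regular point of $\Gamma$,
\[
\big|\bar\xi\wedge\eta\wedge\beta^l\big|^2\leq
C\,\big(\omega^{m+1}\wedge\beta^l\big)\cdot\big(i\xi\wedge\bar\xi\wedge\omega^m\wedge\beta^l\big).
\]
\end{lem}
\begin{proof}
In a local embedding of $X$, choose a coframe at the given point with $\omega=i\sum\zeta_j\wedge\bar\zeta_j$. Write $\eta=\sum\eta_{IJ}\,\zeta_I\wedge\bar\zeta_J$ with $|I|=m+1$ and $|J|=m$. Since $X$ is compact, the coefficients $\eta_{IJ}$ are uniformly bounded.

Let $e$ be a nonzero $(k,0)$-form on the tangent space of $\Gamma$. For $|K|=l$ define numbers $p_{IK}$ and $q_{JK}$ by
\[
\zeta_I\wedge dz_K=p_{IK}\,e,\qquad \xi\wedge\zeta_J\wedge dz_K=q_{JK}\,e .
\]
We have $\beta^l=l!\sum_K i^{l^2}dz_K\wedge d\bar z_K$, and similarly for the powers of $\omega$. Dividing by $i^{k^2}e\wedge\bar e$ gives
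\begin{align*}
\omega^{m+1}\wedge\beta^l&=(m+1)!\,l!\sum|p_{IK}|^2,\\
i\xi\wedge\bar\xi\wedge\omega^m\wedge\beta^l&=m!\,l!\sum|q_{JK}|^2,\\
\big|\bar\xi\wedge\eta\wedge\beta^l\big|&\leq l!\sum|\eta_{IJ}|\,|p_{IK}|\,|q_{JK}| .
\end{align*}
Now apply the Cauchy--Schwarz inequality to the last sum.
\end{proof}

\section{Maps of Finite Volume}\label{Finite}
\subsection{Inequality for the Volume of a Graph}\ \\
\indent
We will bound the mixed volumes one at a time, starting from the top power of $\omega$. Absorbing torsion terms by Cauchy--Schwarz in an induction of this kind is familiar from estimates for the Hermitian Monge--Amp\`ere equation, as in \cite{TW}. It works near a puncture because the cutoff at the inner boundary contributes with a favorable sign.

\begin{prop}\label{main ineq}
There is a constant $C$, depending only on $X$, $\omega$, $N$ and $k$, such that for every closed analytic subset $\Gamma\subset B^*\times X$ of pure dimension $k$,
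\[
W_\Gamma(r)\leq C\,\big(V_\Gamma(r)+b_\Gamma\big)\quad\text{for all}\ 0<r<1/2 .
\]
\end{prop}
\begin{proof}
Put $\rho=|z|^2$, and take $\delta>0$ with $r^2+\delta<1/4$. Choose a smooth function $\chi:\R\to[0,1]$ as follows. It vanishes on $(-\infty,r^2]$, is non-decreasing on $(-\infty,1/4]$, and equals $1$ on $[r^2+\delta,1/4]$. On $[1/4,\infty)$ it is a fixed function, independent of $r$ and $\delta$, which vanishes on $[9/16,\infty)$. Then $\chi(\rho)$ has compact support on $\Gamma$, so the non-negative numbers
\[
I_m=\int_\Gamma\chi(\rho)\,\omega^m\wedge\beta^{k-m},\qquad 0\leq m\leq k,
\]
are finite.

Fix $m\leq k-1$ and put $l=k-m-1$. The form $\chi(\rho)\,i\dbar\rho\wedge\omega^m\wedge\beta^l$ has type $(k-1,k)$, and Stokes' formula for it reads
\[
I_m=-\int_\Gamma\chi'(\rho)\,i\del\rho\wedge\dbar\rho\wedge\omega^m\wedge\beta^l
+\int_\Gamma\chi(\rho)\,i\dbar\rho\wedge\del(\omega^m)\wedge\beta^l .
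\]
On $B$ we have $0\leq i\del\rho\wedge\dbar\rho\leq\beta$. Since $\chi'\geq0$ where $\rho\leq1/4$, the first term on the right is at most $Cb_\Gamma$.

For the second term, apply lemma \ref{CS} with $\eta=\del(\omega^m)$ and $\xi=\del\rho$, followed by the Cauchy--Schwarz inequality for integrals. This bounds it by $C\sqrt{I_mI_{m+1}}$. Hence
\[
I_m\leq Cb_\Gamma+\tfrac12I_m+CI_{m+1}.
\]
As $I_m$ is finite, we obtain $I_m\leq C(b_\Gamma+I_{m+1})$.

We also have $I_k\leq V_\Gamma(r)+b_\Gamma$. By descending induction, $I_m\leq C(V_\Gamma(r)+b_\Gamma)$ for every $m$, with $C$ independent of $\Gamma$, $r$ and $\delta$. Expand $(\omega+\beta)^k$ and let $\delta\to0$ to finish the proof.
\end{proof}

\subsection{Application to Maps and Correspondences}

\begin{thm}\label{main finite}
Let $\Gamma\subset B^*\times X$ be a closed analytic subset of pure dimension $k\geq1$. The closure of $\Gamma$ in $B\times X$ is analytic if and only if $V_\Gamma$ is bounded.
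\end{thm}
\begin{proof}
If the closure is analytic, it has finite volume over $\{|z|\leq1/2\}$ by Lelong's theorem, so $V_\Gamma$ is bounded.

Conversely, if $V_\Gamma$ is bounded then so is $W_\Gamma$, by proposition \ref{main ineq}. Thus $\Gamma$ has finite volume near $\{0\}\times X$. Apply theorem \ref{Bishop} in local embeddings of $B\times X$, with $A=\{z=0\}$.
\end{proof}

Theorem \ref{intro finite} is proposition \ref{main ineq} and theorem \ref{main finite} applied to a graph. Since $N$ is arbitrary, the same criterion holds when the source is a punctured neighborhood of a point of a singular variety.

The next consequence covers the case $\dim X<k$ for correspondences and arbitrary targets, which is discussed in \cite[Remark 8.1]{Ext}.

\begin{cor}
If the projection $\Gamma\to X$ has rank less than $k$ at every regular point, then the closure of $\Gamma$ in $B\times X$ is analytic.
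\end{cor}
\begin{proof}
In this case $V_\Gamma=0$.
\end{proof}

\section{Maps of Slowly Growing Volume}\label{Slow}
\subsection{Inequality for Targets with a Pluriclosed Form}\ \\
\indent
From now on $N=k\geq2$ and $X$ is a compact complex manifold.

\begin{defn}
A smooth real $(k-1,k-1)$-form $\Omega$ on $X$ will be called a \textit{positive pluriclosed form} if $\del\dbar\Omega=0$ and $\Omega$ restricts to a positive volume form on every complex $(k-1)$-plane tangent to $X$.
\end{defn}

\begin{note}
For $k=2$ this is a pluriclosed metric. By Gauduchon's theorem \cite{Ga}, every compact manifold of dimension $k$ has a Hermitian form $\omega$ with $\del\dbar\omega^{k-1}=0$, so it carries a positive pluriclosed form.
\end{note}

In this subsection fix such a form $\Omega$ and a meromorphic map $f:B^*\ratmap X$ with graph $\Gamma$. By compactness, $\Omega$ and $\omega^{k-1}$ are uniformly comparable on $(k-1)$-planes. For a nonzero $(1,0)$-covector $\xi$ on $\Gamma$, the product $i\xi\wedge\bar\xi\wedge\Omega$ depends only on the restriction of $\Omega$ to $\ker\xi$. Therefore on $\Gamma$,
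\begin{equation}\label{pos}
0\leq i\xi\wedge\bar\xi\wedge\omega^{k-1}\leq C\,i\xi\wedge\bar\xi\wedge\Omega .
\end{equation}

The function $t=-\log|z|^2$ is a proper map $\Gamma\to(0,\infty)$, and $\alpha=-i\del\dbar t$ is a semipositive form. Define measures on $(0,\infty)$ by
\[
\mu=t_*(\omega^k),\quad u=t_*(i\del t\wedge\dbar t\wedge\Omega),\quad
\nu=t_*(\alpha\wedge\Omega),\quad p=t_*(-i\dbar t\wedge\del\Omega).
\]
The measure $\mu$ is positive, and so are $u$ and $\nu$ by \eqref{pos}.

\begin{lem}\label{period}
There is a constant $c=c(f)\geq0$ such that the following hold.
\begin{enumerate}
\item $p=c\,dt$.
\item $u=U(t)\,dt$ for a function $U\geq0$ with $U(t)-ct$ non-increasing.
\item If $\gamma$ is a smooth function with compact support in $B$ which is constant near $0$, then
\[
\int_\Gamma i\del\dbar\gamma\wedge\Omega=-c\,\gamma(0).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi$ be a test function on $(0,\infty)$. Stokes' formula for $\chi(t)\,i\dbar t\wedge\Omega$ gives
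\begin{equation}\label{ode}
\int\chi'\,du-\int\chi\,d\nu+\int\chi\,dp=0 .
\end{equation}
Thus $p=u'+\nu$ as distributions, and in particular $p$ is real. Since $\del\dbar\Omega=0$, Stokes' formula for $\chi(t)\,\del\Omega$ gives $\int\chi'\,dp=0$. Hence $p=c\,dt$ for a real constant $c$.

The distribution $u-ct$ has derivative $-\nu\leq0$, so it is a non-increasing function. As $u\geq0$ on the whole half-line, we must have $c\geq0$. This proves (1) and (2).

The integral in (3) vanishes for functions with compact support in $B^*$, because $\del\dbar\Omega=0$. By linearity it is enough to treat $\gamma=\kappa(t)$, where $\kappa=0$ for $t\leq1$ and $\kappa=1$ for $t\geq2$. Then \eqref{ode} with $\chi=\kappa'$ gives
\[
\int_\Gamma i\del\dbar\gamma\wedge\Omega=\int\kappa''\,du-\int\kappa'\,d\nu=-\int\kappa'\,dp=-c .\qedhere
\]
\end{proof}

We will call $c(f)$ the \textit{period} of $f$. For $k=2$ it is, up to normalization, the period over a sphere studied in \cite{Iv1}.

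\begin{prop}\label{nonzero period}
There is a constant $\epsilon_0>0$, depending only on $X$, $\omega$ and $\Omega$, such that
\[
\liminf_{r\to0}\frac{V_f(r)}{\log\log(1/r)}\geq\epsilon_0\,c(f).
\]
\end{prop}
\begin{proof}
We may assume $c>0$. Apply lemma \ref{CS} with $m=k-1$, $\eta=\del\Omega$ and $\xi=\del t$. Together with \eqref{pos} and the Cauchy--Schwarz inequality, it gives
\[
p(J)^2\leq C_1\,\mu(J)\,u(J)
\]
for every relatively compact interval $J\subset(0,\infty)$, with $C_1$ independent of $f$.

Take $J=[s,2s)$. By lemma \ref{period} we have $p(J)=cs$, and $u(J)\leq2cs^2$ once $s$ is large. Therefore
\[
\mu([s,2s))\geq\frac{c}{2C_1}\quad\text{for all large}\ s .
\]
Now $V_f(r)$ is the $\mu$-measure of the interval $(\log4,\,2\log(1/r))$. This interval contains $\log_2\log(1/r)-O(1)$ disjoint intervals of the above kind.
\end{proof}

When the period vanishes we will verify the hypothesis of the continuity principle. For $k=2$ the next statement is due to Ivashkovich \cite{Iv1}, and we follow his strategy of bounding the volumes of slices. Proposition \ref{main ineq} supplies the mixed volumes which appear when $k>2$.

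\begin{prop}\label{zero period}
If $c(f)=0$ and the indeterminacy locus $I$ of $f$ has dimension at most $1$, then $f$ extends meromorphically to $B$.
\end{prop}
\begin{proof}
The set $I$ has countably many components. After a unitary change of coordinates we may therefore assume that $I\cap\{z_1=0\}$ is countable. For small $w\neq0$ let $\Gamma_w\subset B^*\times X$ be the graph of the restriction of $f$ to $\{z_1=w\}$. It has pure dimension $k-1$.

Fix a smooth convex function $\theta$ with $\theta(s)=0$ for $s\leq-1$ and $\theta(s)=s$ for $s\geq1$. For small $\epsilon>0$ put
\[
\ell_\epsilon=\theta\big(\log|z_1/\epsilon|^2\big)+\log\epsilon^2 .
\]
This function is smooth, and constant near $\{z_1=0\}$. On $B$ it satisfies $\log|z_1|^2\leq\ell_\epsilon\leq0$, and $\del\ell_\epsilon$ is $dz_1/z_1$ times a function with values in $[0,1]$. On a resolution of singularities of $\Gamma$, both $\log|z_1|^2$ and $dz_1/z_1$ are locally integrable. So $\ell_\epsilon$ and its first derivatives are bounded in $L^1_{\rm loc}$ there, uniformly in $\epsilon$.

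Let $\psi\geq0$ be smooth with compact support in $B$ and equal to $1$ on $\{|z|\leq3/4\}$. Lemma \ref{period}(3) applied to $\psi\ell_\epsilon$ gives
\[
\int_\Gamma\psi\,i\del\dbar\ell_\epsilon\wedge\Omega
=-\int_\Gamma\big(\ell_\epsilon\,i\del\dbar\psi+i\del\ell_\epsilon\wedge\dbar\psi+i\del\psi\wedge\dbar\ell_\epsilon\big)\wedge\Omega\leq C,
\]
since the derivatives of $\psi$ have compact support in $B^*$.

Next let $\psi_1\geq0$ be smooth with compact support in $B^*$ and equal to $1$ on $\{1/2\leq|z|\leq3/4\}$. Then
\[
\int_\Gamma\psi_1\,i\del\dbar\ell_\epsilon\wedge(\omega+\beta)^{k-1}
=\int_\Gamma\ell_\epsilon\,i\del\dbar\big(\psi_1(\omega+\beta)^{k-1}\big)\leq C .
\]
In both estimates $C$ is independent of $\epsilon$.

On the $z_1$-plane, $i\del\dbar\ell_\epsilon$ is a positive measure of mass $2\pi$ supported in $\{\epsilon/2\leq|z_1|\leq2\epsilon\}$. Add the two estimates and apply \eqref{pos} and Fubini's theorem. We find a point $w$ in this annulus with
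\[
\int_{\Gamma_w\cap\{|z|<1/2\}}\omega^{k-1}+b_{\Gamma_w}\leq C .
\]
Apply proposition \ref{main ineq} to $\Gamma_w$ with $r<|w|$. It bounds the full volume of $\Gamma_w\cap\{|z|<1/2\}$ by a constant independent of $\epsilon$. Letting $\epsilon\to0$ produces a sequence $w_j\to0$ of such points.

Finally choose a small $a>0$ so that the compact set $\{0\}\times\del\Delta^{k-1}(a)$ misses $I$. For $\delta$ small and $a'$ close to $a$, the polydisc $\Delta^1(\delta)\times\Delta^{k-1}(a)$ lies in $\{|z|<1/2\}$, and $f$ is holomorphic on $\Delta^1(\delta)\times(\Delta^{k-1}(a)\setminus\overline{\Delta^{k-1}(a')})$. Theorem \ref{CP} now extends $f$ to a neighborhood of $0$.
\end{proof}

\begin{cor}\label{main loglog}
If the indeterminacy locus of $f$ has dimension at most $1$ and $\liminf_{r\to0}V_f(r)/\log\log(1/r)=0$, then $f$ extends meromorphically to $B$.
\end{cor}
\begin{proof}
Proposition \ref{nonzero period} gives $c(f)=0$, so proposition \ref{zero period} applies.
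\end{proof}

This is the first statement of theorem \ref{intro loglog}. The second will be example \ref{exam loglog}.

\subsection{Manifolds Obtained from Contractions}\label{glue}\ \\
\indent
Both of our examples come from the following version of Kato's construction \cite{Ka}, with the ball replaced by a bundle of balls.

Let $T$ be a compact complex manifold, possibly a point. Let $E\to T$ be a holomorphic vector bundle of rank $k$ with a Hermitian metric, and write $E(a)=\{v\in E:|v|<a\}$. Suppose we are given:
\begin{enumerate}
\item a proper modification $\pi:\hat E\to E$, with $\hat E$ smooth, which is an isomorphism away from the zero section;
\item a holomorphic open embedding $\sigma:E\to\hat E$ such that $F=\pi\circ\sigma$ satisfies $|F(v)|\leq|v|/5$ for $|v|\leq2$.
\end{enumerate}
We will identify nonzero vectors with their preimages in $\hat E$. Put
\[
K=\pi^{-1}\big(\overline{E(1)}\big)\setminus\sigma(E(1)),\qquad
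Y=\pi^{-1}(E(2))\setminus\sigma\big(\overline{E(1/2)}\big).
\]
Then $K$ is a compact manifold whose boundary is the disjoint union of $\{|v|=1\}$ and its image under $\sigma$. The open neighborhood $Y$ of $K$ contains the disjoint collars $S=\{1/2<|v|<2\}$ and $\sigma(S)$.

Let $X$ be obtained from $Y$ by identifying $v$ with $\sigma(v)$ for $v\in S$. Topologically this is $K$ with the two parts of its boundary glued by $\sigma$. Thus $X$ is a compact complex manifold, and the quotient map $q:Y\to X$ is a local biholomorphism.

The map $G=\sigma^{-1}$ is a holomorphic inverse of $F$ on the open set of nonzero vectors in $F(E)$, and its values are nonzero. Start from a nonzero $v\in E(1)$, and apply $G$ for as long as the current vector lies in $F(E(1))$. Each step stays in $E(1)$ and multiplies the norm by at least $5$. So the process stops after a finite number $n(v)$ of steps, at a vector of $K$. Define
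\[
\Phi(v)=q\big(G^{n(v)}v\big).
\]

\begin{lem}\label{developing}
Let $v\in E(1)$ be nonzero and $n=n(v)$. Then $\Phi=q\circ G^n$ on a neighborhood of $v$. In particular $\Phi$ is a local biholomorphism.
\end{lem}
\begin{proof}
If $G^nv\notin F(\overline{E(1)})$, then $n(w)=n$ for all $w$ near $v$. Otherwise $G^{n+1}v$ is defined and has norm $1$. For $w$ near $v$ we then have $G^{n+1}w\in S$, and $n(w)$ is $n$ or $n+1$. The two possible formulas for $\Phi(w)$ agree, because
\[
q(G^{n+1}w)=q(\sigma(G^{n+1}w))=q(G^nw).\qedhere
\]
\end{proof}

\subsection{Orbits Approaching a Curve Rapidly}\label{orbits}\ \\
\indent
For theorem \ref{intro slow} we will take
\[
T=\C^2/\Z[i]^2,\qquad g=\begin{pmatrix}2&1\\1&1\end{pmatrix}\in\operatorname{Aut}(T).
\]
The matrix $g$ has eigenvalues $\lambda>1$ and $\lambda^{-1}$, with real eigenvectors of irrational slope. Taking real and imaginary parts identifies $T$ with $(\R^2/\Z^2)^2$. Each complex eigenline becomes a product of two dense real lines, so its image in $T$ is dense.

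Let $A$ be the product principal polarization of $T$, and put $M=(g^*A\otimes A^{-1})^{\otimes3}$. Since $g$ is real and symmetric, $g^*M\otimes M^{-1}$ is the cube of a line bundle with Hermitian form $g^4-2g^2+1=(g^2-1)^2$. This form is positive definite, so $g^*M\otimes M^{-1}$ is very ample. Choose a section $h$ of it whose zero divisor $D$ is a smooth connected curve.

We will view $h$ as a family of linear maps $h(x):M_x\to M_{g(x)}$. Fix a Hermitian metric on $M$ and scale $h$ so that $|h|\leq1/5$. Put $D_n=g^n(D)$, which is the zero set of $x\mapsto|h(g^{-n}x)|$.

\begin{lem}\label{dense}
The curves $D_n$ are pairwise distinct. Every non-empty relatively open subset $O$ of one of them meets $D_n$ for all sufficiently large $n$.
\end{lem}
\begin{proof}
If two of the curves were equal, a positive power of $g$ would preserve the positive definite Hermitian form of an ample class. This is impossible because $\lambda>1$.

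Choose linear coordinates $(x_1,x_2)$ on $\C^2$ in which $g^{-1}(x_1,x_2)=(\lambda x_1,\lambda^{-1}x_2)$. Neither coordinate is constant on a local branch of a compact curve in $T$, since the curve would then contain a dense line. So the preimage of $O$ in $\C^2$ contains the graph $x_2=\varphi(x_1)$ of a bounded holomorphic function on a disc. Likewise the preimage of $D$ contains a graph
\[
x_1=\tau(x_2),\qquad|x_2-P_2|\leq\delta,
\]
through a point $P=(P_1,P_2)$. We may assume $\delta\leq1$ and $|\tau-P_1|\leq1$.

Call a disc \textit{horizontal} if $x_2$ is constant on it. Horizontal lines are dense in the compact space $T$. Hence there is an $R$ such that every horizontal disc of radius $R$ has a lattice translate passing within $\delta/2$ of $P$ in both coordinates.

The preimage of $g^{-n}(O)$ contains a graph over a disc of radius comparable to $\lambda^n$, and this graph lies within $O(\lambda^{-n})$ of a horizontal disc. For large $n$, a lattice translate of it therefore contains a graph
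\[
x_2=\varphi_n(x_1),\qquad|x_1-P_1|\leq1,\qquad\text{with}\ |\varphi_n-P_2|\leq\delta .
\]
The map $\varphi_n\circ\tau$ sends the closed disc $\{|x_2-P_2|\leq\delta\}$ to itself, so it has a fixed point. This gives a point of $g^{-n}(O)\cap D$, and hence a point of $O\cap D_n$.
\end{proof}

The next argument is Khintchine's \cite{Kh}, with the curves $D_n$ in place of rational lines in the plane. Because $T$ has dimension two, the next curve can be chosen before we leave the present one. This is what gives an estimate for every $n$, and not only along a subsequence.

\begin{prop}\label{singular point}
Let $\eta_1\geq\eta_2\geq\cdots$ be positive numbers. There is a point $x\in T$ such that
\[
0<\prod_{j=1}^n|h(g^{-j}x)|<\eta_n\quad\text{for all}\ n\geq1 .
\]
\end{prop}
\begin{proof}
We will construct integers $1=n_1<n_2<\cdots$ and open sets $U_1=T,U_2,\ldots$ such that for all $j$:
\begin{enumerate}
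\item $U_j$ meets $D_{n_j}$;
\item $\overline{U_{j+1}}\subset U_j$, and $U_{j+1}$ misses $D_n$ for $1\leq n<n_{j+1}$;
\item $|h(g^{-n_j}x)|<\eta_{n_{j+1}}$ for all $x\in U_{j+1}$.
\end{enumerate}
Suppose $n_j$ and $U_j$ have been chosen. By lemma \ref{dense} there is an $n_{j+1}>n_j$ for which $U_j\cap D_{n_j}\cap D_{n_{j+1}}$ is non-empty. This intersection lies in the open set
\[
U'=\{x\in U_j:|h(g^{-n_j}x)|<\eta_{n_{j+1}}\},
\]
so $U'\cap D_{n_{j+1}}$ is infinite. The curves $D_n$ are distinct and irreducible, so only finitely many points of $D_{n_{j+1}}$ lie on some $D_n$ with $1\leq n<n_{j+1}$. Take $U_{j+1}$ to be a small ball in $U'$ around any other point of $U'\cap D_{n_{j+1}}$.

By (2) and compactness there is a point $x\in\bigcap U_j$, and it lies on no $D_n$ with $n\geq1$. So the products are positive. If $n_j\leq n<n_{j+1}$, the $n$th product is at most $|h(g^{-n_j}x)|$, which by (3) is less than $\eta_{n_{j+1}}\leq\eta_n$.
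\end{proof}

\subsection{Maps of Arbitrarily Slow Growth}\ \\
\indent
Keep the notation of subsection \ref{orbits}. Put $E=M^{\oplus k}$ and define
\[
F:E\to E,\qquad F(x,v)=(g(x),h(x)v).
\]
Let $\pi:\hat E\to E$ be the blow-up of the curve $D_1$ in the zero section.

Over a small open set $U\subset T$, trivialize $M$ on $U$ and on $g^{-1}(U)$, and write $h_1(y)=h(g^{-1}y)$. The center of the blow-up has ideal $(h_1,v_1,\ldots,v_k)$. So $\hat E|_U$ is the closure in $U\times\C^k\times\PP^k$ of the graph of
\begin{equation}\label{chart}
(y,v)\mapsto[h_1(y):v_1:\cdots:v_k].
\end{equation}
The open set where the first homogeneous coordinate is nonzero is a copy of $U\times\C^k$, on which $\pi$ is $(y,v')\mapsto(y,h_1(y)v')$. Hence $F$ lifts to an open embedding $\sigma:E\to\hat E$. Since $|h|\leq1/5$, subsection \ref{glue} gives a compact complex manifold $X$ of dimension $k+2$ and a map $\Phi$.

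For $x\in T$ put
\[
r_0=1,\qquad r_n=\prod_{j=1}^n|h(g^{-j}x)| .
\]
Identify the unit ball of the fiber $E_x$ with $B$, and let $f_x:B^*\to X$ be the restriction of $\Phi$. By lemma \ref{developing} it is a holomorphic immersion.

\begin{prop}\label{shells}
There are constants $0<c_1<c_2$ such that, whenever all $r_n$ are positive,
\[
c_1\leq\int_{r_{n+1}\leq|z|<r_n}(f_x^*\omega)^k\leq c_2\quad\text{for all}\ n\geq0 .
\]
\end{prop}
\begin{proof}
The set $F^n(E(1))\cap E_x$ is the open ball of radius $r_n$. So the shell in the statement is the set where $n(z)=n$. Put $y=g^{-n}x$, and note that $y\notin D_1$. The map $G^n$ takes the shell isomorphically onto
\[
\Sigma_y=\{v\in E_y:|h(g^{-1}y)|\leq|v|<1\}\subset K .
\]
The integral is therefore $\int_{\Sigma_y}(q^*\omega)^k$.

The set $\Sigma_y$ contains $\{v\in E_y:1/2\leq|v|<1\}$. The volume of this last set is a positive continuous function of $y\in T$, which gives the lower bound.

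For the upper bound, cover $T$ by finitely many compact sets, each lying in an open set $U$ as above. Regard $\C^k$ as an affine chart of $\PP^k$. Since $K$ is compact, the restriction of $q^*\omega$ to $\Sigma_y$ is at most a uniform multiple of the sum of the Fubini--Study forms of $\PP^k\times\PP^k$. By \eqref{chart}, $\Sigma_y$ lies in the graph of a projective linear automorphism of $\PP^k$. All such graphs have the same homology class, and hence the same volume.
\end{proof}

\begin{proof}[Proof of theorem \ref{intro slow}]
Let $X$ be the manifold just constructed. Given $\phi$, choose positive numbers $\eta_1\geq\eta_2\geq\cdots$ such that
\[
\phi(r)\geq(n+1)^2\quad\text{for}\ 0<r<\eta_n .
\]
Let $x$ be the point given by proposition \ref{singular point}, so that $0<r_n<\eta_n$ for $n\geq1$, and put $f=f_x$. By the lower bound in proposition \ref{shells}, $V_f$ is unbounded. Hence $f$ has no meromorphic extension.

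For $0<r<r_1$ let $n\geq1$ be the integer with $r_{n+1}\leq r<r_n$. It tends to infinity as $r\to0$. The upper bound in proposition \ref{shells} gives $V_f(r)\leq c_2(n+1)$, so proposition \ref{main ineq} gives $W_f(r)\leq C(n+1)$ with $C$ independent of $r$. As $r<\eta_n$, for all small $r$ we have
\[
W_f(r)\leq(n+1)^2\leq\phi(r).\qedhere
\]
\end{proof}

It remains to show that the rate in corollary \ref{main loglog} is attained. The target below is a Kato manifold defined by a monomial map, of the kind studied in \cite{IOP}.

\begin{exam}\label{exam loglog}
In subsection \ref{glue} let $T$ be a point and $E=\C^k$. Blow up the origin, and then blow up the origin of the first standard chart. Call the result $\hat E$. In the second standard chart of the second blow-up, the projection to $\C^k$ is
\[
Q(z)=(z_1z_2,\ z_1z_2^2,\ z_1z_2^2z_3,\ \ldots,\ z_1z_2^2z_k).
\]
Let $\sigma(z)$ be the point of this chart with coordinates $\epsilon z$, so that $F(z)=Q(\epsilon z)$. Every component of $Q$ has degree at least two. Hence for small $\epsilon>0$,
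\[
|F(z)|\leq|z|^2/10\quad\text{for}\ |z|\leq2 .
\]
We obtain a compact manifold $X$ of dimension $k$ and a local biholomorphism $f=\Phi:B^*\to X$.

For each $n$, the map $G^n$ sends the set $\{z:n(z)=n\}$ injectively into $K$. Its image contains every vector $w\in K$ with $|w|<1$ and all coordinates nonzero, because $F^n(w)\neq0$ for such $w$. These vectors have full measure in $K$. Therefore
\[
\int_{\{n(z)=n\}}(f^*\omega)^k=\int_X\omega^k\quad\text{for all}\ n\geq0 .
\]
For $n\geq1$ these sets lie in $\{|z|<1/2\}$. So $V_f$ is unbounded, and $f$ has no meromorphic extension.

On the other hand, $n(z)=n$ implies $z\in F^n(B)$, and hence $|z|\leq10^{-(2^n-1)}$. Only $O(\log\log(1/r))$ values of $n$ can therefore occur on $\{|z|>r\}$. With proposition \ref{main ineq} this gives
\[
W_f(r)=O(\log\log(1/r)),
\]
which completes the proof of theorem \ref{intro loglog}.
\end{exam}

\begin{note}
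For holomorphic maps from $B^*\subset\C^k$ to compact manifolds, the results may be arranged by the dimension of the target. If $\dim X<k$, every map extends. If $\dim X=k$, the slowest possible growth at a non-removable singularity is $\log\log(1/r)$. If $\dim X\geq k+2$, the growth can be arbitrarily slow, as one sees by multiplying the manifold of theorem \ref{intro slow} by a projective space.

We have not determined what happens for general targets of dimension $k+1$. The restriction on the indeterminacy locus in theorem \ref{intro loglog} is used only to apply theorem \ref{CP}, and we have not removed it for $k\geq4$.
\end{note}

\end{document}
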